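\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title{Scaling limits and cutoff for the fifteen puzzle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the fifteen puzzle on the discrete torus of side $n$ and dimension $d\geq2$, scrambled by random moves. Seen from the blank, this chain is a higher-dimensional Rudvalis shuffle. We compute its hydrodynamic limit and prove that the whole board exhibits cutoff at the time predicted by that limit. On the $n\times n$ board, cutoff occurs after $\frac{\pi-1}{\pi^2}\,n^4\log n$ moves, with a window of order $n^4$ and a Gaussian profile. This gives the sharp answer to a question of Diaconis. At twice that time we determine the probability of every configuration up to a factor $1+o(1)$, and so obtain the profiles in separation and in the uniform distance.
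\end{abstract}

\maketitle

\section{Introduction}

On large scales, a conservative particle system is described by a partial differential equation for its density and by a Gaussian field for the fluctuations. These \textit{scaling limits} suggest a rule for the mixing time: the system should forget its initial state once the slowest mode of the equation has decayed to the size of the equilibrium fluctuations. For $N$ particles and a mode that decays at rate $\gamma$, this happens at time $\log N/(2\gamma)$. The distance to equilibrium should then fall from one to zero within a much shorter window, a behaviour known as \textit{cutoff}.

The rule has been confirmed for the exclusion process and the adjacent transposition shuffle on the segment \cite{lacoin}, for that shuffle on the cycle \cite{defant}, and for the exclusion process on a large class of graphs \cite{HKS}. It also motivated Gon\c calves, Jara, Marinho and Moreira \cite{GJMM} to study the scaling limits of the \textit{Rudvalis shuffle}, in which the top card of a deck is moved to one of the last two positions. The order of the mixing time of this shuffle was known from \cite{hildebrand,wilson}, and its cutoff and profile were recently obtained by Jiang \cite{jiang}.

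In the book that introduced the Rudvalis shuffle, Diaconis \cite{diaconis} also asked how long it takes to scramble the \textit{fifteen puzzle}. An $n\times n$ board with periodic boundary carries $n^2-1$ numbered tiles and one blank, and at each step the blank is exchanged with a random neighbouring tile. The two problems are close relatives. In the frame of the blank, a move is a translation of the board composed with a transposition of two neighbouring sites, which is the two-dimensional form of Rudvalis's move. However, in all the chains mentioned above each swap is decided by a fresh coin or clock. In the puzzle, the path of the blank determines the entire permutation.

Morris and Raymer \cite{MR} proved that the mixing time of the puzzle lies between $cn^4\log n$ and $Cn^4\log^2n$. Chu and Hough \cite{CH} improved the upper bound to $Cn^4\log n$ and showed that a single tile mixes in order $n^4$ moves. To our knowledge, neither cutoff nor the leading constant was known. In this work we prove that cutoff occurs after
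$$
\frac{\pi-1}{\pi^2}\,n^4\log n
$$
moves and we determine the limit profile. We prove the corresponding statement in every dimension $d\geq2$. The factor $\pi-1$ comes from the diffusion constant of the hydrodynamic equation. It is known in the physics literature on a tracer driven by a single vacancy \cite{BH}.

The main step is a sharp $L^2$ bound, for which we sort eigenfunctions by the number $k$ of tiles on which they depend. When $k$ is small compared with the volume, we remove one tile at a time and show that each removal lowers the eigenvalue by almost the relaxation rate of one tile. When $k$ is comparable to the volume, the obstruction is that the blank may avoid a macroscopic region, and we show that this is too costly to matter. Several tools are borrowed. The comparison with $3$-cycles follows the method of \cite{DSC}, which was applied to the puzzle in \cite{MR,CH}. Our one-tile eigenfunctions are analogues of those of Wilson \cite{wilson}. The extraction of a profile from finitely many levels is in the spirit of Teyssier \cite{teyssier}, and the localization formula of Section~\ref{s:dense} comes from the theory of Schr\"odinger operators \cite{simon}.

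The paper is organized as follows. Section~\ref{s2} defines the model and states the results. Section~\ref{s3} constructs the one-tile eigenfunctions and derives the hydrodynamic limit. Section~\ref{s4} deduces cutoff and the profiles from the $L^2$ bound, which is proved in Section~\ref{s5}.

\section{Notation and results}\label{s2}

\subsection{The sliding puzzle}
Fix $d\geq2$. Let $V=(\bb Z/n\bb Z)^d$, $N=n^d$, $M=N-1$ and $\bb U=\{\pm e_1,\dots,\pm e_d\}$. A configuration is a bijection $\sigma:\{0,1,\dots,M\}\to V$. We write $y=\sigma(0)$ for the position of the blank, $x_i=\sigma(i)$ for the position of tile $i$, and $\Sigma$ for the set of configurations. For $e\in\bb U$, the configuration $\sigma^e$ is obtained by exchanging the contents of $y$ and $y+e$. For $F:\Sigma\to\bb C$, put
$$
\nabla_eF(\sigma)=F(\sigma^e)-F(\sigma),\qquad \mc LF=-\sum_{e\in\bb U}\nabla_eF .
$$
The \textit{sliding puzzle} is the Markov chain $\{\sigma_t\}_{t\geq0}$ with generator $-\mc L$. It makes $2d$ moves per unit of time on average. The blank performs a simple random walk, whose spectral gap is $\lambda=2-2\cos(2\pi/n)$. For any set of tiles, the positions of those tiles and of the blank form a Markov chain.

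We write $\E$ for the uniform average over $\Sigma$, and $\langle F,F'\rangle=\E[F\overline{F'}]$, with norm $\|\cdot\|$. The operator $\mc L$ is self-adjoint, and its Dirichlet form is
$$
\mc E(F)=\langle\mc LF,F\rangle=\frac12\sum_{e\in\bb U}\|\nabla_eF\|^2 .
$$
Constants $c,C>0$ depend only on $d$ and on parameters declared fixed, and $n$ is always large.

\subsection{Stationary measures}
For odd $n$ the chain is irreducible. For even $n$ it has two communicating classes of equal size. They are distinguished by the conserved quantity $\varsigma(\sigma)\in\{\pm1\}$, the sign of $\sigma$ multiplied by $(-1)^{y_1+\dots+y_d}$; see \cite{rwilson} or Lemma~\ref{words} below. Let $\Omega$ be a communicating class and $\mu$ the uniform measure on it, with expectation $\E_\mu$ and $L^2$ norm $\|\cdot\|_\mu$. For $\sigma,\tau\in\Omega$, let
$$
f_t^\sigma(\tau)=|\Omega|\,\bb P_\sigma(\sigma_t=\tau)
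$$
be the density of the law of $\sigma_t$. Translations of the board and relabellings of the tiles commute with the dynamics and act transitively on $\Sigma$. Hence distances to equilibrium do not depend on the starting point.

\subsection{Hydrodynamic limit}
Define
\begin{equation}\label{constants}
\alpha=\int_{[-\pi,\pi]^d}\frac{\sin^2\theta_1}{\sum_{j=1}^d(1-\cos\theta_j)}\,\frac{d\theta}{(2\pi)^d},\qquad
\kappa=\frac{1-\alpha}{1+\alpha},\qquad \gamma=\frac{4\pi^2\kappa}{n^{d+2}} .
\end{equation}
Since $\sin^2\theta_1<2(1-\cos\theta_1)$ almost everywhere, we have $0<\alpha<2/d$, and so $0<\kappa<1$. For $d=2$, integrating over $\theta_2$ and substituting $v=\cos\theta_1$ gives
$$
\alpha=\frac1\pi\int_{-1}^1\sqrt{\frac{1+v}{3-v}}\,dv=1-\frac2\pi,\qquad\text{so that}\qquad \kappa=\frac1{\pi-1}.
$$

As in \cite{GJMM}, we obtain a particle system by colouring a set $A_n$ of tiles black. Let $\pi^n_t$ be the measure on the unit torus that gives mass $1/N$ to the point $x_i/n$ for each $i\in A_n$, with positions taken at time $tn^{d+2}$.

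\begin{theorem}\label{hydro}
Assume that $\pi_0^n$ is deterministic and converges weakly to $\varrho_0(v)dv$. Then, for each $t\geq0$, $\pi^n_t$ converges weakly in probability to $\varrho_t(v)dv$, where $\varrho$ solves $\partial_t\varrho=\kappa\Delta\varrho$ with initial condition $\varrho_0$.
\end{theorem}

\subsection{Cutoff and limit profiles}
In the original time scale, the slowest mode of this equation decays at rate $\gamma$. For $s\in\bb R$, let
$$
t_n(s)=\frac{\log N}{2\gamma}+\frac s\gamma .
$$
We now state our main result.

\begin{theorem}\label{main}
For every $d\geq2$, every $s\in\bb R$ and any starting configurations $\sigma$,
$$
\lim_{n\to\infty}\big\|\bb P_\sigma(\sigma_{t_n(s)}\in\cdot)-\mu\big\|_{\rm TV}=\erf\Big(\frac{\sqrt d}{2}\,e^{-s}\Big),
\qquad
\lim_{n\to\infty}\big\|f^\sigma_{t_n(s)}-1\big\|_\mu^2=e^{2de^{-2s}}-1 .
$$
In particular, the puzzle exhibits cutoff at time $\frac{d}{8\pi^2\kappa}n^{d+2}\log n$, with a window of order $n^{d+2}$.
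\end{theorem}

For $d=2$, the expected number of moves up to the cutoff time is $4t_n(0)=\frac{\pi-1}{\pi^2}n^4\log n$.

At twice this time we can describe the law pointwise. Let
$$
\mc C(\sigma,\tau)=\frac2N\sum_{i=1}^M\sum_{j=1}^d\cos\frac{2\pi(\sigma(i)_j-\tau(i)_j)}{n}.
$$

\begin{theorem}\label{local}
For every $s\in\bb R$,
$$
\lim_{n\to\infty}\ \max_{\sigma,\tau\in\Omega}\Big|f^\sigma_{2t_n(s)}(\tau)-\exp\big(e^{-2s}\,\mc C(\sigma,\tau)\big)\Big|=0 .
$$
Consequently, at time $2t_n(s)$ the separation distance $1-\min_\tau f^\sigma(\tau)$ converges to $1-e^{-2de^{-2s}}$, and the uniform distance $\max_\tau|f^\sigma(\tau)-1|$ converges to $e^{2de^{-2s}}-1$.
\end{theorem}

Both theorems rest on the following bound, whose proof occupies Section~\ref{s5}.

\begin{theorem}\label{L2}
For every $s\in\bb R$, we have $\limsup_{n\to\infty}\|f^\sigma_{t_n(s)}\|_\mu^2\leq e^{2de^{-2s}}$.
\end{theorem}

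\begin{remark}
The periodic boundary, which is also the setting of \cite{MR,CH}, is used in the proofs. We do not treat the board with walls or boards with several blanks.
\end{remark}

\section{Hydrodynamic limit}\label{s3}

\subsection{Eigenfunctions of one tile}
For $\xi\in\bb Z^d$, let $\psi_\xi(x)=e^{2\pi\ii\,\xi\cdot x/n}$. The next lemma corrects $\psi_\xi$ into an exact eigenfunction of the chain formed by one tile, at $x$, and the blank, at $y$. Here $\|\cdot\|_1$ denotes the unnormalized sum of absolute values.

\begin{lemma}\label{one}
Fix $\xi\in\bb Z^d\setminus\{0\}$. There is a function $\Psi_\xi(x,y)=\psi_\xi(x)u(y-x)$ with $\mc L\Psi_\xi=\gamma_\xi\Psi_\xi$ such that:
\begin{enumerate}
\item[(a)] $u=1+O(n^{-1}\log n)$ uniformly;
\item[(b)] $|\nabla_e\Psi_\xi|\leq w(y-x)$ for all $e\in\bb U$, where $\|w\|_1\leq Cn^{-1}\log n$;
\item[(c)] $\gamma_\xi=|\xi|^2\gamma\,\big(1+O(n^{-1}\log n)\big)$;
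\item[(d)] $\sum_{x\neq y}\Psi_\xi(x,y)=0$ for every $y$.
\end{enumerate}
\end{lemma}

We choose these functions so that $\Psi_{-\xi}=\overline{\Psi_\xi}$. We will often use (b) in the form
\begin{equation}\label{wsmall}
\frac{\|w\|_1^2}{N^2}\leq C\gamma\,\frac{\log^2n}{N}.
\end{equation}

\begin{proof}
Let $\theta=2\pi\xi/n$. The function $\psi_\xi(x)u(y-x)$ is an eigenfunction of $\mc L$ exactly when $u$ is an eigenvector of the Hermitian operator on $V\setminus\{0\}$ given by
$$
\mc L_\theta u(r)=\sum_{e:\,r+e\neq0}\big(u(r)-u(r+e)\big)+\one_{\{r\in\bb U\}}\big(u(r)-e^{\ii\theta\cdot r}u(-r)\big).
$$
Let $\gamma_\xi$ be its smallest eigenvalue and $u$ an eigenvector with $\sum|u|^2=M$. Using the constant function as a test vector, we get
\begin{equation}\label{energy}
\sum_{\{r,r'\}}|u(r)-u(r')|^2+\sum_{j=1}^d|u(e_j)-e^{\ii\theta_j}u(-e_j)|^2=M\gamma_\xi\leq|\theta|^2,
\end{equation}
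where the first sum is over the edges of $V\setminus\{0\}$.

Set $u(0)=u(e_1)$, and let $\Delta_nu(r)=\sum_e(u(r+e)-u(r))$ be the Laplacian of $V$. The eigenvalue equation becomes
$$
-\Delta_nu=\gamma_\xi u+b,
$$
where $b$ is supported on $\bb U\cup\{0\}$ and $b(e)=e^{\ii\theta\cdot e}u(-e)-u(0)$ for $e\in\bb U$. Since $d\geq2$, any two points of $\bb U$ are joined by a path of length at most four that avoids the origin. So \eqref{energy} gives $b=O(n^{-1})$. Summing the equation over $V$ gives $\sum b=-\gamma_\xi\sum u=O(n^{-2})$.

Let $q_t$ be the heat kernel of $\Delta_n$ and let $\mc G=\int_0^\infty(q_t-1/N)\,dt$ be the Green function. The standard bounds $\|\nabla^jq_t\|_1\leq C(1+t)^{-j/2}e^{-ct/n^2}$ on its spatial differences of order $j=1,2$ give
$$
\|\nabla\mc G\|_1\leq Cn,\qquad \|\nabla^2\mc G\|_1\leq C\log n .
$$
Up to an additive constant, $u=\mc G*(b+\gamma_\xi u)$. Writing $b=(\sum b)\delta_0+\sum_eb(e)(\delta_e-\delta_0)$, we obtain
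$$
\|\nabla u\|_1\leq Cn^{-2}\,n+Cn^{-1}\log n+C\gamma_\xi N n\leq Cn^{-1}\log n .
$$
Together with \eqref{energy}, this proves (b). It also bounds the oscillation of $u$, so (a) holds after multiplying $u$ by a phase.

To prove (c), let $p_j=u(e_j)-u(-e_j)$ and $\alpha_n=\mc G(0)-\mc G(2e_1)$. By Fourier expansion, $\alpha_n$ is a Riemann sum for the integral in \eqref{constants}. The integrand is bounded and has gradient $O(1/|\theta|)$, so $\alpha_n=\alpha+O(n^{-1})$. The function $r\mapsto\mc G(r-e_j)-\mc G(r+e_j)$ vanishes when $r_j=0$ and equals $\pm\alpha_n$ at $\pm e_j$. Hence
$$
p_j=\alpha_n\big(b(e_j)-b(-e_j)\big)+O(n\gamma_\xi)=\alpha(2\ii\theta_j-p_j)+O(n^{-2}\log n),
$$
that is, $p_j=\frac{2\ii\alpha}{1+\alpha}\theta_j+O(n^{-2}\log n)$. Summing $\mc L_\theta u=\gamma_\xi u$ over $r\neq0$ now gives
$$
\gamma_\xi\sum_{r\neq0}u(r)=\sum_{e\in\bb U}(1-e^{-\ii\theta\cdot e})u(e)=\sum_{j=1}^d(\theta_j^2+\ii\theta_jp_j)+O(n^{-3}\log n)=\kappa|\theta|^2+O(n^{-3}\log n),
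$$
which is (c).

Finally, conditioning on $y$ commutes with $\mc L$. By (c) we have $0<\gamma_\xi<\lambda$, and the walk of the blank has no eigenvalue in this interval. Thus $\E[\Psi_\xi\mid y]=0$, which is (d).
\end{proof}

\subsection{Characterization of the limit}

\begin{proof}[Proof of Theorem~\ref{hydro}]
Fix $\xi\neq0$ and let $\Phi=N^{-1}\sum_{i\in A_n}\Psi_\xi(x_i,y)$. Then $\mc L\Phi=\gamma_\xi\Phi$ and $|\nabla_e\Phi|\leq\|w\|_1/N$. By Dynkin's formula and \eqref{wsmall}, for all $t\geq0$,
$$
\bb E_\sigma\big|\Phi(\sigma_t)-e^{-\gamma_\xi t}\Phi(\sigma)\big|^2\leq\frac{d}{\gamma_\xi}\,\frac{\|w\|_1^2}{N^2}\leq C\,\frac{\log^2n}{N}.
$$
By Lemma~\ref{one}, $\Phi$ differs by $o(1)$ from a Fourier coefficient of the empirical measure, and $n^{d+2}\gamma_\xi\to4\pi^2\kappa|\xi|^2$. The total mass is conserved. So every Fourier coefficient of $\pi^n_t$ converges in probability to that of $\varrho_t$.
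\end{proof}

\section{Cutoff and limit profiles}\label{s4}

In this section we deduce Theorems~\ref{main} and \ref{local} from Theorem~\ref{L2}. Throughout, $s$ is fixed, $t=t_n(s)$ and $z=e^{-s}$.

\subsection{Equilibrium fluctuations}
For $\sigma\in\Omega$, define real functions of $\eta\in\Omega$ by
$$
Z_i^\sigma(\eta)=\sum_{|\xi|=1}\overline{\Psi_\xi(\sigma(i),\sigma(0))}\,\Psi_\xi(\eta(i),\eta(0)),\qquad
Y^\sigma=\frac1{\sqrt N}\sum_{i=1}^MZ_i^\sigma .
$$

\begin{lemma}\label{clt}
Let $\sigma,\tau\in\Omega$ depend arbitrarily on $n$. Under $\mu$:
\begin{enumerate}
\item[(a)] $\E_\mu[e^{vY^\sigma}]\leq2e^{Cv^2}$ for all $v\in\bb R$;
\item[(b)] $Y^\sigma$ converges in law to $\mc N(0,2d)$, and $N^{-1}\sum_i(Z_i^\sigma)^2\to2d$ in probability;
\item[(c)] if $\mc C(\sigma,\tau)\to c_*$, then $Y^\sigma+Y^\tau$ converges in law to $\mc N(0,4d+2c_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
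Condition on the position of the blank, and suppose first that $n$ is odd, so that the tiles are uniformly arranged. Then $Z_i^\sigma=a(i,\eta(i))$ for a bounded $M\times M$ array $a$. By Lemma~\ref{one}(d), its row and column sums vanish. By Lemma~\ref{one}(a), uniformly in $i$ and $x$,
$$
a(i,x)=\mc K(x-\sigma(i))+o(1),\qquad \mc K(x)=2\sum_{j=1}^d\cos(2\pi x_j/n).
$$
Revealing the tiles one at a time and applying Azuma's inequality gives (a).

Hoeffding's theorem \cite{hoeffding} states that, for uniformly bounded arrays with vanishing row and column sums such that $M^{-2}\sum a^2\to v^2$, the sum $M^{-1/2}\sum_ia(i,\eta(i))$ converges in law to $\mc N(0,v^2)$. (When $v=0$, its variance tends to zero.) Since $N^{-1}\sum_x\mc K(x-x')\mc K(x-x'')=\mc K(x'-x'')$, this gives both Gaussian limits. The average $N^{-1}\sum_i(Z^\sigma_i)^2$ has mean $2d+o(1)$ and variance $O(1/N)$.

For even $n$, the arrangement is uniform on one parity class. Its density with respect to the uniform arrangement is at most $2$, and exchanging two tiles changes $Y^\sigma$ by $O(N^{-1/2})$. So the same conclusions hold.
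\end{proof}

\subsection{Approximation of the density}

\begin{lemma}\label{approx}
For any starting configurations $\sigma$, we have $\big\|f_t^\sigma-\exp(zY^\sigma-dz^2)\big\|_\mu\to0$.
\end{lemma}

\begin{proof}
We omit $\sigma$ from the notation. For fixed $m$, let
$$
Y_k=N^{-k/2}\sum_{|I|=k}\ \prod_{i\in I}Z_i,\qquad Q_m=\sum_{k=0}^mz^kY_k,\qquad \Gamma_m=\sum_{k=0}^m\frac{(2dz^2)^k}{k!},
$$
where $I$ runs over sets of tiles. By Newton's identities, $Y_k$ is a fixed polynomial in $Y$ and the power sums $N^{-j/2}\sum_iZ_i^j$ with $j\geq2$. These power sums are bounded. They converge in probability to $2d$ for $j=2$ and to $0$ for $j\geq3$. By Lemma~\ref{clt}, it follows that $\|Y_k-h_k(Y)\|_\mu\to0$, where the Hermite polynomials $h_k$ are defined by $e^{zv-dz^2}=\sum_kz^kh_k(v)$. Under $\mc N(0,2d)$ they are orthogonal, with squared norms $(2d)^k/k!$. Hence
\begin{equation}\label{Qm}
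\|Q_m\|_\mu^2\to\Gamma_m,\qquad \big\|Q_m-e^{zY-dz^2}\big\|_\mu^2\to\Gamma_\infty-\Gamma_m .
\end{equation}

We now bound $\bb E_\sigma[Y_k(\sigma_t)]$ from below. For $\boldsymbol\xi=(\xi_1,\dots,\xi_k)$ with all $|\xi_i|=1$, let $\Psi_{\boldsymbol\xi}=\prod_{i=1}^k\Psi_{\xi_i}(x_i,y)$. Expanding the product in $Y_k$ gives a sum over $\boldsymbol\xi$ and over the initial positions of $k$ tiles, whose terms are values of $\overline{\Psi_{\boldsymbol\xi}}\,e^{-t\mc L}\Psi_{\boldsymbol\xi}$. This function is translation invariant, so we may also average over the initial position of the blank. We obtain
$$
\bb E_\sigma[Y_k(\sigma_t)]=N^{-k/2}\binom Mk\sum_{\boldsymbol\xi}\big\langle e^{-t\mc L}\Psi_{\boldsymbol\xi},\Psi_{\boldsymbol\xi}\big\rangle .
$$
Let $w$ be the largest of the $2d$ functions given by Lemma~\ref{one}(b) for $|\xi|=1$. By the product rule,
$$
\Big|\mc L\Psi_{\boldsymbol\xi}-\Big(\sum_i\gamma_{\xi_i}\Big)\Psi_{\boldsymbol\xi}\Big|\leq C\sum_{i<j}w(y-x_i)\,w(y-x_j).
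$$
By \eqref{wsmall}, the right-hand side has mean $O(\gamma N^{-1}\log^2n)$. Thus $\Psi_{\boldsymbol\xi}$ has norm $1+o(1)$ and Rayleigh quotient $k\gamma(1+O(n^{-1}\log n))$. Jensen's inequality for its spectral measure gives
$$
\langle e^{-t\mc L}\Psi_{\boldsymbol\xi},\Psi_{\boldsymbol\xi}\rangle\geq(1-o(1))e^{-k\gamma t}=(1-o(1))N^{-k/2}z^k .
$$
There are $(2d)^k$ choices of $\boldsymbol\xi$, so $\liminf\E_\mu[f_tQ_m]\geq\Gamma_m$. By Theorem~\ref{L2} and \eqref{Qm},
$$
\limsup_{n\to\infty}\|f_t-Q_m\|_\mu^2\leq\Gamma_\infty-2\Gamma_m+\Gamma_m=\Gamma_\infty-\Gamma_m .
$$
We conclude by using \eqref{Qm} once more and letting $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $v=\sqrt{2d}\,z$ and let $\mc Z$ be a standard Gaussian variable. By Lemmas~\ref{clt} and \ref{approx}, $\frac12\E_\mu|f_t^\sigma-1|$ converges to $\frac12\bb E|e^{v\mc Z-v^2/2}-1|=\erf(v/\sqrt8)$, and $\|f_t^\sigma\|_\mu^2$ converges to $e^{v^2}$.
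\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
It is enough to consider subsequences of pairs $(\sigma,\tau)$ along which $\mc C(\sigma,\tau)$ converges to some $c_*$. By reversibility and Lemmas~\ref{clt} and \ref{approx},
$$
f^\sigma_{2t}(\tau)=\E_\mu[f_t^\sigma f_t^\tau]=\E_\mu\big[e^{z(Y^\sigma+Y^\tau)-2dz^2}\big]+o(1)\longrightarrow e^{z^2c_*}.
$$
For the last two assertions, note that $|\mc C|\leq2d$ and $\mc C(\sigma,\sigma)\to2d$. The limit $-2d$ is attained by translating $\sigma$ by $\lfloor n/2\rfloor$ in every coordinate and, if parity requires it, exchanging two tiles.
\end{proof}

\section{Proof of Theorem \ref{L2}}\label{s5}

\subsection{Decomposition into levels}
The group $S_M$ acts on $L^2(\Sigma)$ by relabelling the tiles, and this action commutes with $\mc L$. For a partition $\nu$ of $M$, let $\mc I_\nu$ be the corresponding isotypic component and $\nu'$ the conjugate partition. The \textit{level} of $\nu$ is $M-\nu_1$. We call $\nu$ \textit{admissible} if $n$ is odd or $\nu_1\geq\nu_1'$.

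By reversibility and transitivity, $\|f_t^\sigma\|_\mu^2=(|\Omega|/|\Sigma|)\Tr e^{-2t\mc L}$. For even $n$, multiplication by $\varsigma$ commutes with $\mc L$ and maps $\mc I_\nu$ onto $\mc I_{\nu'}$. So in both cases
\begin{equation}\label{trace}
\|f_t^\sigma\|_\mu^2\leq\sum_{\nu\text{ admissible}}\Tr_{\mc I_\nu}e^{-2t\mc L}.
\end{equation}

Let $\mc H_k$ be the space of functions of $(x_1,\dots,x_k,y)$ that are orthogonal to every function of $y$ and $k-1$ of these tiles. For $k=0$ it consists of all functions of $y$. It is invariant under $\mc L$, and its dimension is at most $N^{k+1}$.

By the branching rule, the representation $\nu$ has a nonzero vector fixed by $S_{M-k}$ exactly when its level is at most $k$. Therefore the $\binom Mk$ copies of $\mc H_k$, one for each set of $k$ tiles, project onto the sum of the components of level $k$. The projection commutes with $\mc L$. Hence, for every eigenvalue,
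\begin{equation}\label{mult}
\text{multiplicity at level }k\ \leq\ \binom Mk\times\text{multiplicity in }\mc H_k .
\end{equation}

Let $\mc W_k\subset\mc H_k$ be the span of the eigenfunctions with eigenvalue at most $4k\gamma$. We need four lemmas, which are proved in the next four subsections.

\begin{lemma}\label{crude}
There is $c_0\in(0,1]$ such that $\mc L\geq c_0k\gamma$ on $\mc I_\nu$ for every admissible $\nu$ of level $k$.
\end{lemma}

\begin{lemma}\label{count}
There are $\varepsilon_1,C_0,C_1>0$ such that, for $1\leq k\leq\varepsilon_1N$ and $K=(N/k)^{1/(d+2)}$,
$$
\dim\mc W_k\leq\big(C_1N^{C_0/K^2}\big)^k .
$$
\end{lemma}

\begin{lemma}\label{sharp}
Fix $\varepsilon\in(0,1)$. There is $\beta>0$ such that $\mc L\geq k\gamma(1-N^{-\beta})$ on $\mc H_k$ for all $k\leq N^{1-\varepsilon}$. Moreover, for fixed $k\geq1$ and large $n$, at most $(2d)^k$ eigenvalues on $\mc H_k$, counted with multiplicity, are at most $(k+\frac12)\gamma$.
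\end{lemma}

\begin{lemma}\label{dense}
Fix $\delta\in(0,1)$ and let $T_\delta=(1+2\delta)\lambda^{-1}N\log N$. Then $\Tr e^{-T_\delta\mc L}\leq N^{4\delta N}$ for large $n$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{L2}]
Let $t=t_n(s)$, so that $e^{-2\gamma t}=e^{-2s}/N$. Take $\varepsilon=c_0/4$. Choose $\varepsilon_0\leq\varepsilon_1$ so small that $C_0/K^2\leq c_0/4$ whenever $k\leq\varepsilon_0N$. We split the right-hand side of \eqref{trace}.

Level $0$ contributes at most $1+Ne^{-2\lambda t}=1+o(1)$. By \eqref{mult}, the eigenvalues larger than $4k\gamma$ at levels $1\leq k\leq\varepsilon_0N$ contribute at most
$$
\sum_{k\geq1}N^{2k+1}\big(e^{-8s}N^{-4}\big)^k=o(1).
$$
At these levels it remains to consider eigenvalues at most $4k\gamma$.

If $1\leq k\leq N^{1-\varepsilon}$, Lemma~\ref{count} gives $\dim\mc W_k\leq(2C_1)^k$. By Lemma~\ref{sharp}, level $k$ then contributes at most $(Ce^{-2s})^k/k!$. For fixed $k$, the eigenvalues above $(k+\frac12)\gamma$ contribute $O(N^{-1/2})$, and the others contribute at most $(2de^{-2s})^k/k!+o(1)$. By dominated convergence, these levels together contribute at most $e^{2de^{-2s}}-1+o(1)$.

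If $N^{1-\varepsilon}<k\leq\varepsilon_0N$, then $\binom Mk\leq(eN^\varepsilon)^k$. By Lemmas~\ref{crude} and \ref{count}, level $k$ contributes at most $(CN^{-c_0/2})^k$. The sum over these levels is $o(1)$.

Finally, we consider $k>\varepsilon_0N$. Since $\gamma N/\lambda\to\kappa$, we have
$$
\gamma(2t-T_\delta)=\big(1-(1+2\delta)\kappa+o(1)\big)\log N .
$$
As $\kappa<1$, this is positive for small $\delta$. By Lemmas~\ref{crude} and \ref{dense}, the admissible components of these levels contribute at most
$$
e^{-(2t-T_\delta)c_0\varepsilon_0N\gamma}\Tr e^{-T_\delta\mc L}\leq\exp\Big\{\big(4\delta-c_0\varepsilon_0(1-(1+2\delta)\kappa)+o(1)\big)N\log N\Big\}.
$$
This tends to zero if $\delta$ is small enough.
\end{proof}

\subsection{Moving tiles}
For a permutation $g$ of $V$, let $\sigma^g$ be the configuration obtained by moving the content of $y+r$ to $y+g(r)$ for every $r\in V$. Let $F^g(\sigma)=F(\sigma^g)$. Any sequence of moves acts as $\sigma\mapsto\sigma^g$ for some $g$, and the \textit{length} of $g$ is the least number of moves that realize it. Each move is a bijection of $\Sigma$. So if $g$ has length at most $p$, the triangle inequality gives
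\begin{equation}\label{path}
\|F^g-F\|^2\leq2p^2\,\mc E(F).
\end{equation}

\begin{lemma}\label{words}
\begin{enumerate}
\item[(a)] A $3$-cycle of nonzero sites within distance $L$ of the origin has length at most $CL$.
\item[(b)] For each $v\in V\setminus\{0\}$ there is a permutation $g_v$ of length at most $Cn$ that sends $0$ to $v$ and moves at most $2d+1$ sites.
\item[(c)] If $n$ is odd, every transposition of nonzero sites has length at most $Cn$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Three sites cannot disconnect $\bb Z^d$. Hence deleting at most three sites from $V$ increases distances between the remaining sites by at most a constant. To advance a tile to a neighbouring site, we walk the blank to that site without touching the tile, and then exchange the two. We can do this while also avoiding two other prescribed sites. Once the blank is next to the tile, each further step of the tile takes a bounded number of moves.

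In this way we carry the three tiles, one after another, to $e_1$, $e_1+e_2$ and $e_2$, never disturbing those already placed. We then bring the blank to $0$, avoiding all three. After $p$ moves nothing has travelled farther than $p$, so this preparation takes $O(L)$ moves. Walking the blank around the unit square, in one of the two directions, permutes the three tiles as required. Reversing the preparation restores all other tiles.

(b) We first show that, for $e\in\bb U$ and odd $p<n$, the transposition of $0$ and $pe$ has length $O(p)$. Walk the blank $p$ steps in direction $e$. It remains to shift the contents of $0,e,\dots,(p-1)e$ cyclically by one step. As $p$ is odd, this shift is the product of $3$-cycles on the triples $\{(j-2)e,(j-1)e,je\}$, applied in the order $j=p-1,p-3,\dots,2$. Let the blank step onto an adjacent parallel line and walk back along it. As it passes each triple, it performs that $3$-cycle in a bounded number of moves, by (a). It then retraces its steps to $pe$. The $3$-cycles do not touch the sites of this walk, so retracing cancels its effect.

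Each nonzero coordinate of $v$, taken in $\{1,\dots,n-1\}$, is odd or a sum of two positive odd numbers. Composing at most $2d$ such transpositions gives $g_v$.

(c) Use the transposition above with $p=n-2$, and then take two more steps in the same direction. The blank is back at $0$, and the net effect is the transposition of $-2e$ and $-e$. Any other transposition differs from this one by at most two $3$-cycles.
\end{proof}

For a partition $\nu$ of $p$, let $r_2(\nu)$ and $r_3(\nu)$ be its normalized characters at a transposition and at a $3$-cycle. Let $D(\nu)=p-\max(\nu_1,\nu_1')$.

\begin{lemma}\label{char}
For large $p$, we have $1-r_2(\nu)\geq(p-\nu_1)/p$ and $1-r_3(\nu)\geq cD(\nu)/p$.
\end{lemma}

\begin{proof}
Let $\mathrm{ct}$ denote the content of a box, its column minus its row. The sum of all transpositions acts in $\nu$ as $\sum\mathrm{ct}$, and the sum of all $3$-cycles acts as $\sum\mathrm{ct}^2-\binom p2$, where the sums are over the boxes of $\nu$ \cite{jucys}. The first bound follows from $\sum\mathrm{ct}\leq\sum_i\binom{\nu_i}2\leq p(\nu_1-1)/2$. For the second, note that
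$$
2\binom p3\big(1-r_3(\nu)\big)=\sum_{j=0}^{p-1}j^2-\sum\mathrm{ct}^2 .
$$
We may assume that $\nu_1\geq\nu_1'$. If $\nu_1<p/2$, then $\sum\mathrm{ct}^2\leq p^3/4$, and the right-hand side is at least $cp^3$. Otherwise, list the $D=D(\nu)$ boxes outside the first row, row by row. The $i$-th has $|\mathrm{ct}|\leq i$, so the right-hand side is at least $\sum_{i=1}^D\big((\nu_1+i-1)^2-i^2\big)\geq D(\nu_1-1)^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{crude}]
Let $F\in\mc I_\nu$. Applying a uniformly chosen $3$-cycle to the occupied sites is the same as applying one to the labels. Thus the average of $\|F^g-F\|^2$ over the $3$-cycles $g$ of $V\setminus\{0\}$ equals $2(1-r_3(\nu))\|F\|^2$. By \eqref{path} and Lemmas~\ref{words} and \ref{char},
$$
\mc E(F)\geq c\,\frac{D(\nu)}{Nn^2}\,\|F\|^2 .
$$
For even $n$, admissibility means that $D(\nu)=k$. For odd $n$, the same argument with transpositions gives the bound with $k$ in place of $D(\nu)$.
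\end{proof}

\subsection{Counting small eigenvalues}
We call the tiles $1,\dots,k$, and the sites they occupy, \textit{tagged}, and we write $\bx=(x_1,\dots,x_k)$. For $F\in\mc W_k$, let $G=\E[F\mid\bx]$ be its average over the position of the blank. The next lemma says that $F$ hardly depends on the blank.

\begin{lemma}\label{blank}
Let $1\leq k\leq N/2$ and $F\in\mc W_k$. For $r\neq0$, let $A_r$ be the event that $y+r$ is tagged. Then
$$
\E\big[|F|^2\one_{A_r}\big]\leq C\frac kN\|F\|^2,\qquad \|F-G\|^2\leq C\frac kN\|F\|^2 .
$$
\end{lemma}

\begin{proof}
Note that $n^2\mc E(F)\leq C(k/N)\|F\|^2$. For $r'\notin\{0,r\}$, choose a $3$-cycle $g$ of nonzero sites with $g(r)=r'$. Then $\sigma\in A_r$ if and only if $\sigma^g\in A_{r'}$. By \eqref{path},
$$
\E\big[|F|^2\one_{A_r}\big]\leq2\,\E\big[|F|^2\one_{A_{r'}}\big]+Cn^2\mc E(F).
$$
Averaging over $r'$ proves the first bound, since $\sum_{r'}\one_{A_{r'}}=k$.

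For the second bound, we write
$$
\|F-G\|^2=\frac1{2(N-k)}\sum_{v\neq0}\E\big[\one_{A_v^c}\,|F(\bx,y+v)-F(\bx,y)|^2\big].
$$
Fix $v$ and take $g_v$ from Lemma~\ref{words}(b). If $g_v$ moves no tagged tile, then $F(\bx,y+v)=F(\sigma^{g_v})$. This part of the expectation is at most $Cn^2\mc E(F)$. Otherwise $A_r$ occurs for one of boundedly many $r\notin\{0,v\}$. We then bound the square by $2|F(\bx,y)|^2+2|F(\bx,y+v)|^2$. The first bound of the lemma, applied to $A_r$ and, after the change of variables $y\mapsto y+v$, to $A_{r-v}$, finishes the proof.
\end{proof}

We extend $G$ by zero to tuples of $V^k$ with a repeated entry. We give every point of $V^k$ the mass $1/(N)_k$, where $(N)_k=N(N-1)\cdots(N-k+1)$, so that the norm of $G$ is unchanged. For $\xi\in\bb Z^d\cap(-n/2,n/2]^d$, let $P_{i,\xi}$ be the orthogonal projection onto the Fourier mode $\psi_\xi$ in the variable $x_i$. Since $F\in\mc H_k$, we have $P_{i,0}G=0$ for every $i$.

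\begin{lemma}\label{weyl}
There are $\varepsilon_1,C_0>0$ such that, for $1\leq k\leq\varepsilon_1N$, $K=(N/k)^{1/(d+2)}$ and $F\in\mc W_k$, we have $\|G\|^2\geq\frac12\|F\|^2$ and
\begin{equation}\label{weyleq}
\sum_{i=1}^k\sum_\xi\min(|\xi|^2,K^2)\,\|P_{i,\xi}G\|^2\leq C_0k\,\|G\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{blank} if $\varepsilon_1$ is small. Let $L=\lfloor n/K\rfloor$ and $B=\{-L,\dots,L\}^d$. Then $k/|B|\leq CK^{-2}$. For small $\varepsilon_1$ we also have $L\leq n/8$ and $k\leq|B|/8$. Let $\bx^{i,v}$ be the tuple $\bx$ with $x_i$ replaced by $x_i+v$, and put
$$
\mc S=\frac1{|B|\,(N)_k}\sum_{v\in B}\ \sum_{i=1}^k\ \sum_{\bx\in V^k}\big|G(\bx^{i,v})-G(\bx)\big|^2 .
$$
The average of $|\psi_\xi(v)-1|^2$ over $v\in B$ is at least $c\min(|\xi|^2/K^2,1)$. So it is enough to prove that $\mc S\leq CkK^{-2}\|F\|^2$.

The terms in which one of the two tuples has a repeated entry contribute at most $2k^2|B|^{-1}\|G\|^2$. Consider any other term with $v\neq0$. For at least half of the pairs $(a,b)\in B^2$, the sites $x_i+a$ and $x_i+b$ differ from each other, from $x_i+v$ and from all tagged sites. For such a pair we place the blank at $y=x_i+a$. Then $F(\bx^{i,v},y)=F^g(\bx,y)$, where $g$ is the $3$-cycle $-a\mapsto v-a\mapsto b-a\mapsto-a$. Therefore
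$$
\tfrac13\big|G(\bx^{i,v})-G(\bx)\big|^2\leq|(F^g-F)(\bx,y)|^2+|(F-G)(\bx,y)|^2+|(F-G)(\bx^{i,v},y)|^2 .
$$
We average over these pairs $(a,b)$ and sum over $i$ and $\bx$.

For fixed $(v,a,b)$, the map $(i,\bx)\mapsto(\bx,y)$ is injective, because $i$ is the tile at $y-a$. By \eqref{path} and Lemma~\ref{words}(a), the first term thus contributes at most $CNL^2\mc E(F)$ to $\mc S$. For the other two terms we fix $(i,v,b)$ and bound the sum over $a$ by a sum over all positions of the blank. They contribute at most $CkN|B|^{-1}\|F-G\|^2$. Using $\mc E(F)\leq4k\gamma\|F\|^2$ and Lemma~\ref{blank}, we get
$$
\mc S\leq Ck\Big(\frac{L^2}{n^2}+\frac k{|B|}\Big)\|F\|^2\leq CkK^{-2}\|F\|^2.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
The linear map $F\mapsto G$ is injective on $\mc W_k$. By \eqref{weyleq} and the min-max principle, $\dim\mc W_k$ is at most the number of tuples $(\xi_1,\dots,\xi_k)$ with $\sum_i\min(|\xi_i|^2,K^2)\leq C_0k$. In such a tuple, at most $C_0k/K^2$ entries satisfy $|\xi_i|\geq K$. Their indices and values can be chosen in at most $2^kN^{C_0k/K^2}$ ways. The other entries satisfy $\sum|\xi_i|^2\leq C_0k$, so they can be chosen in at most $e^{C_0k}\big(\sum_{\xi\in\bb Z^d}e^{-|\xi|^2}\big)^k$ ways.
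\end{proof}

\subsection{Removing one tile}

\begin{proof}[Proof of Lemma~\ref{sharp}]
Let $\beta=\frac13\min(\varepsilon,1/d)$ and $\Lambda_k=k\gamma(1-N^{-\beta})$. We prove that $\mc L\geq\Lambda_k$ on $\mc H_k$ by induction on $k$. The case $k=0$ is trivial. Let $1\leq k\leq N^{1-\varepsilon}$, and let $F\in\mc H_k$ satisfy $\|F\|=1$ and $\mc LF=\Lambda F$. We may assume that $\Lambda\leq4k\gamma$, so that $F\in\mc W_k$. The constants below do not depend on $k$.

Fix $\xi\neq0$, and let $\Psi_\xi$ and $w$ be as in Lemma~\ref{one}. Let $\mc F_i$ be the $\sigma$-algebra generated by $y$ and the tagged tiles other than $i$. Put
$$
\Psi=\Psi_\xi(x_i,y),\qquad H_i=\E\big[\overline\Psi F\mid\mc F_i\big],\qquad m_\xi=\frac1k\sum_{i=1}^k\|H_i\|^2 .
$$
If $H'$ is $\mc F_i$-measurable and does not depend on some tagged tile $j\neq i$, then $\langle H_i,H'\rangle=\langle F,\Psi H'\rangle=0$. So $H_i$ belongs to a copy of $\mc H_{k-1}$, and the induction hypothesis gives $\mc E(H_i)\geq\Lambda_{k-1}\|H_i\|^2$.

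The product rule reads
$$
\mc L(\Psi H_i)=\gamma_\xi\Psi H_i+\Psi\,\mc LH_i-\sum_e\nabla_e\Psi\,\nabla_eH_i .
$$
We take the inner product with $F$. Since $H_i$ and $\mc LH_i$ are $\mc F_i$-measurable, we obtain
\begin{equation}\label{identity}
(\Lambda-\gamma_\xi)\|H_i\|^2=\mc E(H_i)-\mc R_i,\qquad \mc R_i=\sum_e\langle\nabla_e\Psi\,\nabla_eH_i,F\rangle .
\end{equation}
The function $\nabla_eH_i$ is also $\mc F_i$-measurable, and $\E[w(y-x_i)\mid\mc F_i]\leq\|w\|_1/(N-k)$. By the Cauchy--Schwarz inequality,
$$
|\mc R_i|^2\leq C\,\mc E(H_i)\,\frac{\|w\|_1}N\,a_i,\qquad a_i=\E\big[w(y-x_i)|F|^2\big].
$$
By Lemma~\ref{blank},
$$
\sum_{i=1}^ka_i=\sum_{r\neq0}w(-r)\,\E\big[|F|^2\one_{A_r}\big]\leq C\,\frac kN\,\|w\|_1 .
$$
Let $\zeta=(kN)^{-1/2}$. We insert Young's inequality $|\mc R_i|\leq\zeta\mc E(H_i)+C\zeta^{-1}N^{-1}\|w\|_1a_i$ into \eqref{identity} and average over $i$. With \eqref{wsmall}, this gives
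$$
\big(\Lambda-\gamma_\xi-(1-\zeta)\Lambda_{k-1}\big)m_\xi\geq-C\zeta^{-1}\gamma\,\frac{\log^2n}N .
$$
Since $m_\xi\leq C$ and $\zeta\Lambda_{k-1}\leq\gamma\sqrt{k/N}$, we conclude that
\begin{equation}\label{key}
\big(\Lambda-\gamma_\xi-\Lambda_{k-1}\big)\,m_\xi\geq-C\gamma\,\sqrt{k/N}\,\log^2n .
\end{equation}

We next compare $H_i$ with $P_{i,\xi}G$. By Lemmas~\ref{one}(a) and \ref{blank}, replacing $\Psi$ by $\psi_\xi(x_i)$ and $F$ by $G$ changes $H_i$ by $o(1)$ in norm, uniformly in $k$. The result is $(N-k)^{-1}\sum_{x_i\neq y}\overline{\psi_\xi(x_i)}G(\bx)$. Adding the term $x_i=y$ changes this by at most $1/(N-k)$ in norm. The complete sum has squared norm $\frac{N(N-k+1)}{(N-k)^2}\|P_{i,\xi}G\|^2$. Hence
\begin{equation}\label{proj}
\|H_i\|\geq\|P_{i,\xi}G\|-o(1).
\end{equation}

In Lemma~\ref{weyl} we have $K\geq N^{\varepsilon/(d+2)}$. So, on average over $i$, the modes with $|\xi|^2>2C_0$ carry at most half of $\|G\|^2$, and the zero mode carries none. By \eqref{proj}, one of the finitely many $\xi$ with $0<|\xi|^2\leq2C_0$ satisfies $m_\xi\geq c$. For this $\xi$, \eqref{key} and Lemma~\ref{one}(c) give
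$$
\Lambda\geq\Lambda_{k-1}+\gamma\big(1-Cn^{-1}\log n-CN^{-\varepsilon/2}\log^2n\big)\geq\Lambda_k .
$$
This completes the induction.

Now fix $k$ and suppose that $\Lambda\leq(k+\frac12)\gamma$. For fixed $\xi$ with $|\xi|^2\geq2$, the first factor in \eqref{key} is at most $-\gamma/3$. Hence $m_\xi\to0$, and $\|P_{i,\xi}G\|\to0$ for every $i$ by \eqref{proj}. For any fixed $R$, \eqref{weyleq} shows that the modes with $|\xi|^2>R$ carry mass at most $C_0k/R$. Therefore $G$ lies within $o(1)$ of the span of the products $\prod_i\psi_{\xi_i}(x_i)$ with all $|\xi_i|=1$. This span has dimension $(2d)^k$. By Lemma~\ref{blank}, orthonormal eigenfunctions $F$ give asymptotically orthonormal functions $G$. So for large $n$ there cannot be $(2d)^k+1$ of them.
\end{proof}

\subsection{Confinement of the blank}\label{s:dense}

\begin{proof}[Proof of Lemma~\ref{dense}]
Let $R$ be a large integer, to be chosen depending on $\delta$. Partition $V$ into $R^d$ boxes $B$ with sides $\lfloor n/R\rfloor$ or $\lceil n/R\rceil$. Let $\Sigma_y$ be the set of configurations with the blank at $y$. The group $\prod_BS(B\setminus\{y\})$ acts freely on $\Sigma_y$ by permuting sites. Let $D_B$ be the operator that acts on each $L^2(\Sigma_y)$ as multiplication by $D(\nu)$ on the $\nu$-isotypic component for $S(B\setminus\{y\})$. These operators are self-adjoint and commute with each other. Informally, $D_B$ counts the tiles of $B$ on whose order a function depends. Let $D=\sum_BD_B$. We will prove the operator inequality
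\begin{equation}\label{opineq}
D\leq(1+2\delta)\frac N\lambda\,\mc L+3\delta N .
\end{equation}

We first check that this suffices. The space $L^2(\Sigma_y)$ is a sum of at most $R^{dN}$ copies of the regular representation of the product group. The squared dimensions of the partitions of $p$ with first row $p-j$ sum to at most $\binom pj^2j!$ \cite{DS}, and the same holds for the first column. For $p\leq N$ we therefore have
$$
\sum_{\nu\vdash p}(\dim\nu)^2N^{-D(\nu)}\leq2\sum_j\binom pj^2j!\,N^{-j}\leq2^{p+1}.
$$
By \eqref{opineq} and the min-max principle, for large $n$,
$$
\Tr e^{-T_\delta\mc L}\leq N^{3\delta N}\Tr N^{-D}\leq N^{3\delta N}\,N\,R^{dN}\,2^{N+R^d}\leq N^{4\delta N}.
$$

To prove \eqref{opineq}, we localize in the joint spectrum of the operators $D_B$. Let $\Pi_{\mathbf l}$ be the joint spectral projections, where $\mathbf l=(l_B)_B$. A move of the blank from $y$ to $y'$ commutes with the action of $S(B\setminus\{y,y'\})$. By the branching rule, restricting to this subgroup from $S(B\setminus\{y\})$ or from $S(B\setminus\{y'\})$ removes at most one box from $\nu$, and so lowers $D(\nu)$ by $0$ or $1$. It follows that $\Pi_{\mathbf l}\mc L\Pi_{\mathbf l'}=0$ unless $|l_B-l'_B|\leq1$ for every $B$.

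Choose a Lipschitz function $\varphi\geq0$, supported on $[0,2]$, with $\sum_{j\in\bb Z}\varphi(\cdot-j)^2=1$. For an integer vector $\mathbf j=(j_B)_B$, let
$$
\phi_{\mathbf j}(\mathbf l)=\prod_B\varphi\Big(\frac{l_B}{\delta|B|}-j_B\Big),\qquad F_{\mathbf j}=\sum_{\mathbf l}\phi_{\mathbf j}(\mathbf l)\,\Pi_{\mathbf l}F .
$$
Since $\sum_{\mathbf j}\phi_{\mathbf j}^2=1$ and $\|\mc L\|\leq4d$, we have
\begin{equation}\label{ims}
\sum_{\mathbf j}\mc E(F_{\mathbf j})-\mc E(F)=-\frac12\sum_{\mathbf j,\mathbf l,\mathbf l'}\big(\phi_{\mathbf j}(\mathbf l)-\phi_{\mathbf j}(\mathbf l')\big)^2\langle\mc L\Pi_{\mathbf l}F,\Pi_{\mathbf l'}F\rangle\leq\frac{C(R,\delta)}{N^2}\|F\|^2 .
\end{equation}

Fix $\mathbf j$ with $F_{\mathbf j}\neq0$, and let $\omega_B=\max(\delta j_B,0)\in[0,1]$. The function $F_{\mathbf j}$ has components only where $\omega_B\leq l_B/|B|\leq\omega_B+2\delta$ for every $B$. Define two functions of the position of the blank by $\omega(y)=\omega_B$ for $y\in B$ and $U(y)=\E[|F_{\mathbf j}|^2\mid y]^{1/2}$. Let $\bar\omega$ and $\bar U$ be their means.

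Each move is a bijection from $\Sigma_y$ to $\Sigma_{y+e}$, so $|U(y+e)-U(y)|^2\leq\E[|\nabla_eF_{\mathbf j}|^2\mid y]$. The Poincar\'e inequality for the walk of the blank then gives
\begin{equation}\label{dia}
\Var(U)\leq\lambda^{-1}\mc E(F_{\mathbf j}).
\end{equation}
By Lemma~\ref{char}, $\omega(y)U(y)^2$ is at most a constant times the average of $\E[|F_{\mathbf j}^g-F_{\mathbf j}|^2\mid y]$ over the $3$-cycles $g$ of the tiles in the box containing $y$. These form a fraction at least $c$ of all $3$-cycles within $\ell^\infty$-distance $2n/R$ of the blank. By \eqref{path} and Lemma~\ref{words}(a),
\begin{equation}\label{pot}
\E[\omega U^2]\leq C\,(n/R)^2\,\mc E(F_{\mathbf j}),
\end{equation}
where $C$ depends only on $d$.

Since $0\leq\omega\leq1$, we have $\Var(\omega)\leq\bar\omega(1-\bar\omega)$. Hence
$$
\bar\omega\,\bar U=\E[\omega U]-\E[(\omega-\bar\omega)(U-\bar U)]\leq\sqrt{\bar\omega\,\E[\omega U^2]}+\sqrt{\bar\omega(1-\bar\omega)\Var(U)} .
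$$
Squaring, dividing by $\bar\omega$ and adding $\bar\omega\Var(U)$, we obtain
$$
\bar\omega\,\E[U^2]\leq(1+\delta^{-1})\,\E[\omega U^2]+(1+\delta)\Var(U),
$$
an inequality that is trivial when $\bar\omega=0$. By \eqref{dia} and \eqref{pot}, if $R$ is large enough in terms of $\delta$, the right-hand side is at most $(1+2\delta)\lambda^{-1}\mc E(F_{\mathbf j})$. Since $\E[U^2]=\|F_{\mathbf j}\|^2$, it follows that
$$
\langle DF_{\mathbf j},F_{\mathbf j}\rangle\leq N(\bar\omega+2\delta)\|F_{\mathbf j}\|^2\leq(1+2\delta)\frac N\lambda\,\mc E(F_{\mathbf j})+2\delta N\|F_{\mathbf j}\|^2 .
$$
We sum over $\mathbf j$ and use \eqref{ims}. The localization error is $O(n^2/N)\|F\|^2$, which is at most $\delta N\|F\|^2$ for large $n$. This proves \eqref{opineq} and completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} M.~J.~A.~M. Brummelhuis and H.~J. Hilhorst, Single-vacancy induced motion of a tracer particle in a two-dimensional lattice gas, \textit{J. Stat. Phys.} 53 (1988).

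\bibitem{CH} Y. Chu and R. Hough, Solution of the 15 puzzle problem, arXiv:1908.07106.

\bibitem{defant} C. Defant, Cutoff for the adjacent transposition shuffle on a cycle, arXiv:2609.40076.

\bibitem{diaconis} P. Diaconis, \textit{Group Representations in Probability and Statistics}, Institute of Mathematical Statistics, 1988.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste, Comparison techniques for random walk on finite groups, \textit{Ann. Probab.} 21 (1993).

\bibitem{DS} P. Diaconis and M. Shahshahani, Generating a random permutation with random transpositions, \textit{Z. Wahrsch. Verw. Gebiete} 57 (1981).

\bibitem{GJMM} P. Gon\c calves, M. Jara, R. Marinho and D. Moreira, Scaling limits for Rudvalis card shuffles, arXiv:2209.10213.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez, Universality of cutoff for the exclusion process, arXiv:2609.31187.

\bibitem{hildebrand} M. Hildebrand, \textit{Rates of Convergence of Some Random Processes on Finite Groups}, Ph.D. thesis, Harvard University, 1990.

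\bibitem{hoeffding} W. Hoeffding, A combinatorial central limit theorem, \textit{Ann. Math. Statist.} 22 (1951).

\bibitem{jiang} Y. Jiang, Cutoff and a Gaussian-shift profile for the Rudvalis shuffle, arXiv:2611.01597.

\bibitem{jucys} A.-A.~A. Jucys, Symmetric polynomials and the center of the symmetric group ring, \textit{Rep. Math. Phys.} 5 (1974).

\bibitem{lacoin} H. Lacoin, Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion, \textit{Ann. Probab.} 44 (2016).

\bibitem{MR} B. Morris and A. Raymer, Mixing time of the fifteen puzzle, \textit{Electron. J. Probab.} 22 (2017).

\bibitem{simon} B. Simon, Semiclassical analysis of low lying eigenvalues I, \textit{Ann. Inst. H. Poincar\'e Sect. A} 38 (1983).

\bibitem{teyssier} L. Teyssier, Limit profile for random transpositions, \textit{Ann. Probab.} 48 (2020).

\bibitem{wilson} D.~B. Wilson, Mixing time of the Rudvalis shuffle, \textit{Electron. Commun. Probab.} 8 (2003).

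\bibitem{rwilson} R.~M. Wilson, Graph puzzles, homotopy, and the alternating group, \textit{J. Combin. Theory Ser. B} 16 (1974).

\end{thebibliography}

\end{document}
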